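\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Cee{\mathbb{C}}
\def\Ar{\mathbb{R}}
\def\Pee{\mathbb{P}}
\def\scrO{\mathcal{O}}
\def\db{\bar{\partial}}
\def\ii{\sqrt{-1}\,}
\def\Bl{\operatorname{Bl}}
\def\tr{\operatorname{tr}}

\title{A metric criterion for the $\partial\bar{\partial}$-lemma on complex threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A Hermitian metric $\omega$ on a compact complex threefold defines a Schr\"odinger operator on functions, with potential given by $\omega\wedge\ii\partial\db\omega$. We show that, if this operator has only one nonpositive eigenvalue and $h^{0,1}=h^{2,0}=0$, then the $\partial\db$-lemma holds and the Hodge structure on $H^3$ is polarized. Every Clemens manifold carries a balanced metric of this kind, which answers a question of Friedman. The least possible number of nonpositive eigenvalues is a bimeromorphic invariant, and it does not increase under small smoothings of normal models with arbitrary singularities.
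\end{abstract}
\maketitle

\section*{Introduction}

A \textsl{Clemens manifold} is produced from a Calabi-Yau threefold in two steps. One contracts disjoint rational curves of type $(-1,-1)$ whose classes span $H^4$, and then passes to a sufficiently small smoothing of the resulting double points. Since $b_2=0$, no deformation of such a manifold is bimeromorphic to a K\"ahler manifold. Nevertheless, Friedman \cite{Friedman} proved that the general one satisfies the $\partial\db$-lemma. Li \cite{Li} extended this to all small smoothings and showed that the Hodge structure on $H^3$ is polarized. Both arguments use the limiting mixed Hodge structure, as do the criteria of Chen \cite{Chen} and Sano \cite{Sano} for semistable degenerations.

On a K\"ahler manifold these properties come from the metric. Friedman asked, in the introduction to \cite{Friedman}, whether Clemens manifolds also have metrics which account for the Hodge decomposition and, if possible, for the Hodge-Riemann inequalities. The usual candidates do not work. By Fu-Li-Yau \cite{FLY}, Clemens manifolds have balanced metrics ($d\omega^2=0$) and no pluriclosed ones ($\partial\db\omega=0$), and a balanced metric alone does not give a Hodge decomposition.

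This paper answers both parts of the question affirmatively. For a Hermitian metric $\omega$ on a compact complex threefold $X$, let $n(\omega)$ be the number of nonpositive eigenvalues of the scalar operator
$$\Delta-\frac{\omega\wedge\ii\partial\db\omega}{dV}.$$
This number is a conformal invariant, and it is $1$ for a K\"ahler metric. We show that the failure of the Hodge-Riemann inequality in bidegree $(2,1)$ is bounded in terms of $n(\omega)$ (Theorem~\ref{index}). In particular, if $n(\omega)\leq 1$ and $H^1(X;\scrO_X)=H^0(X;\Omega^2_X)=0$, then $X$ satisfies the $\partial\db$-lemma and $H^3(X)$ is polarized. For a balanced metric the operator is $\Delta-|\partial\omega|^2$, so the condition bounds the torsion in terms of the spectrum of the Laplacian. Every Clemens manifold has a balanced metric with $n(\omega)=1$ (Theorem~\ref{main}).

The criterion applies well beyond double points. Let $\nu(X)$ be the minimum of $n(\omega)$ over all Hermitian metrics. We prove that $\nu$ is a bimeromorphic invariant, and that $\nu(X_t)\leq\nu(Y)$ whenever $X_t$ is a small smoothing of a normal compact space bimeromorphic to $Y$ (Theorem~\ref{smoothing}). Thus $\nu\leq 1$ for every threefold reached from a K\"ahler one by finitely many bimeromorphic maps and small smoothings of normal spaces. For example, let $X_0$ be a compact three dimensional space with rational singularities, not necessarily isolated, which has a K\"ahler resolution with $h^{0,1}=h^{0,2}=0$. Then all small smoothings of $X_0$ satisfy the $\partial\db$-lemma and the Hodge-Riemann inequalities (Corollary~\ref{hodge}). Unlike the criteria of \cite{Chen} and \cite{Sano}, this requires no information about monodromy.

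The index argument we use is adapted from recent work of Ren and Tang \cite[\S5]{RT}, who introduced it to find closed representatives for the Aeppli classes of pluriclosed metrics. Here it is applied to arbitrary metrics and coupled with the intersection form. The sign of $\omega\wedge\ii\partial\db\omega$ in a conformal class, which in our terms is governed by the first eigenvalue, was studied by Fu-Wang-Wu \cite{FWW}. What matters here is the second eigenvalue.

Section 1 defines $n(\omega)$ and reduces the $\partial\db$-lemma to a statement about $(2,1)$-forms. Section 2 proves the criterion. Section 3 shows that a metric can be changed at will near an analytic subset without increasing $n(\omega)$, and deduces the results on smoothings. The balanced metrics are constructed in Section 4, and Section 5 discusses the limits of the criterion.

\section{Preliminaries}

A \textsl{threefold} means a compact connected complex manifold of dimension three. We write $dd^c=\ii\partial\db$. A Hermitian metric is identified with its form $\omega=\ii\sum\varphi_j\wedge\bar\varphi_j$. The monomials in the $\varphi_j,\bar\varphi_j$ are orthonormal, $dV=\omega^3/6$, and $\Delta=d^*d$. For $3$-forms $\xi,\xi'$ on a threefold $X$, set
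$$h(\xi,\xi')=\ii\int_X\xi\wedge\bar\xi'.$$
This Hermitian form is positive definite on $(3,0)$-forms. If $W$ is a primitive $(2,1)$-form, i.e.\ $\omega\wedge W=0$, then $\ii W\wedge\overline W=-|W|^2dV$.

\begin{definition}
Define the function $V_\omega$ by $V_\omega\,dV=\omega\wedge dd^c\omega$, and let
$$q_\omega(f)=\int_X\left(|df|^2-V_\omega|f|^2\right)dV.$$
Let $n(\omega)$ be the number of nonpositive eigenvalues of $\Delta-V_\omega$, counted with multiplicity. Equivalently, $n(\omega)$ is the largest dimension of a vector space of functions on which $q_\omega\leq0$; this is the same over $\Ar$ and over $\Cee$. Finally, let $\nu(X)=\min_\omega n(\omega)$.
\end{definition}

\begin{lemma}\label{conformal}
For every smooth complex function $f$,
$$q_\omega(f)=h\big(\partial(f\omega),\partial(f\omega)\big).$$
In particular $q_{u\omega}(f)=q_\omega(uf)$ for $u>0$, so that $n(\omega)$ depends only on the conformal class of $\omega$.
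\end{lemma}
\begin{proof}
The right side equals $-\int f\omega\wedge dd^c(\bar f\omega)$. Since $\int a\wedge dd^cb$ is a real symmetric form on real $(1,1)$-forms, we may assume that $f$ is real. Expand $\ii\partial(f\omega)\wedge\db(f\omega)$. The two diagonal terms are $\ii\partial f\wedge\db f\wedge\omega^2=|df|^2dV$ and $f^2\ii\partial\omega\wedge\db\omega$. The two cross terms are conjugate, and by Stokes' theorem each has integral
$$\frac{\ii}{2}\int\partial(f^2)\wedge\omega\wedge\db\omega=-\frac12\int f^2\left(\ii\partial\omega\wedge\db\omega+\omega\wedge dd^c\omega\right).$$
Adding the four terms gives $q_\omega(f)$.
\end{proof}

\begin{remark}\label{balancedremark}
If $\omega$ is K\"ahler, then $V_\omega=0$ and $n(\omega)=1$. If $\omega$ is balanced, then $\partial\omega$ is primitive, and expanding $dd^c(\omega^2)=0$ gives $V_\omega=|\partial\omega|^2$. So a balanced metric has $n(\omega)=1$ if, for instance, $|\partial\omega|^2$ is everywhere less than the first positive eigenvalue of $\Delta$.
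\end{remark}

Recall the Bott-Chern and Aeppli groups
$$H^{p,q}_{BC}=\frac{\ker\partial\cap\ker\db}{\operatorname{Im}\partial\db},\qquad H^{p,q}_A=\frac{\ker\partial\db}{\operatorname{Im}\partial+\operatorname{Im}\db}.$$
They are finite dimensional, and $H^{p,q}_{BC}$ is dual to $H_A^{3-p,3-q}$ under integration \cite{Schweitzer}. The form $h$ descends to $H^{2,1}_{BC}$.

\begin{lemma}\label{reduction}
Let $X$ be a threefold.
\begin{itemize}
\item[\rm(i)] If $H^1(X;\scrO_X)=H^0(X;\Omega^2_X)=0$, then $H_A^{1,0}(X)=0$.
\item[\rm(ii)] If $H_A^{1,0}(X)=0$ and $h$ is nondegenerate on $H^{2,1}_{BC}(X)$, then $X$ satisfies the $\partial\db$-lemma.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Let $\beta$ be a $(1,0)$-form with $\partial\db\beta=0$. Then $\partial\beta$ is holomorphic, hence zero. So $\bar\beta$ is $\db$-closed, hence $\db$-exact.

(ii) Let $j^k$ be the natural map from Bott-Chern to Aeppli cohomology in total degree $k$. The components of a $d$-exact form lie in $\operatorname{Im}\partial+\operatorname{Im}\db$, so it suffices to show that every $j^k$ is injective.

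This is clear for $k=0$. It holds for $k=1$ because pluriharmonic functions on $X$ are constant. If a $2$-form $\partial a+\db b$ of pure type is closed, then $\partial\db a=\partial\db b=0$. Since $H_A^{1,0}$ and its conjugate $H_A^{0,1}$ vanish, $\partial a$ and $\db b$ are then $\partial\db$-exact. Thus $j^2$ is injective. A class in the kernel of $j^3$ is $h$-orthogonal to all closed forms of the same type, and so is zero.

Now suppose that $j^{k+1}$ is injective, and let $\alpha$ be a $k$-form of pure type with $\partial\db\alpha=0$. Then $\partial\alpha=\partial\db a$ and $\db\alpha=\db\partial b$ for some $a$ and $b$, and $\alpha-\db a-\partial b$ is closed. Hence $j^k$ is surjective, and by duality $j^{6-k}$ is injective. Taking $k=0,1,2$ finishes the proof.
\end{proof}

\section{The index inequality}

\begin{theorem}\label{index}
Let $\omega$ be a Hermitian metric on a threefold $X$, and let $P\subseteq H^{2,1}_{BC}(X)$ be a subspace, possibly zero, on which $h$ is positive semidefinite. Then
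$$\dim P\leq n(\omega)-1+\dim H_A^{1,0}(X).$$
\end{theorem}
\begin{proof}
Let $A^{p,q}$ be the space of smooth $(p,q)$-forms. For $a\in\Cee^*$, define $D_a\colon A^{1,0}\to A^{3,2}$ by
$$D_a\beta=\omega\wedge\Big(\partial\db\beta+a\,\partial\big((\partial^*\beta)\,\omega\big)\Big).$$
Identify $A^{1,0}$ with $A^{3,2}$ by wedging with $\omega^2$, and consider the principal symbol at a real covector with $(1,0)$-part $\zeta\neq0$. Up to nonzero constants, the two terms of $D_a$ have symbols
$$\beta\mapsto\omega\wedge\ii\zeta\wedge\bar\zeta\wedge\beta=\tfrac12|\zeta|^2\,\omega^2\wedge\beta^\perp\qquad\text{and}\qquad\beta\mapsto a\langle\beta,\zeta\rangle\,\omega^2\wedge\zeta,$$
where $\beta^\perp$ is the component of $\beta$ orthogonal to $\zeta$. Thus $D_a$ is elliptic for all $a\in\Cee^*$, and for one value of $a$ its symbol is a constant multiple of $|\zeta|^2\operatorname{Id}$. Since $\Cee^*$ is connected, $D_1$ has index zero.

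Lift $P$ isomorphically to a space of closed $(2,1)$-forms. Given $(\beta,c,\xi)\in A^{1,0}\oplus\Cee\oplus P$, set
$$f=c+\partial^*\beta,\qquad W=\xi+\partial\db\beta+\partial(f\omega).$$
The map $(\beta,c,\xi)\mapsto\omega\wedge W$ has index $1+\dim P$, so its kernel $K$ has dimension at least $1+\dim P$.

On $K$, the form $W$ is primitive. By Stokes' theorem, $\partial\db\beta$ is $h$-orthogonal to every $\partial\db$-closed form, and $\partial(f\omega)$ is $h$-orthogonal to the closed form $\xi$. So Lemma~\ref{conformal} gives
\begin{equation}\label{identity}
-\|W\|^2=h(W,W)=h(\xi,\xi)+q_\omega(f).
\end{equation}
Since $h(\xi,\xi)\geq0$, we get $q_\omega(f)\leq0$. Hence the linear map $(\beta,c,\xi)\mapsto f$ has rank at most $n(\omega)$ on $K$.

Suppose that $(\beta,c,\xi)\in K$ and $f=0$. Then $c=0$ and $\partial^*\beta=0$, because $\partial^*\beta$ has mean zero. By \eqref{identity}, $W=0$. So $\xi=-\partial\db\beta$ is zero in $H^{2,1}_{BC}$, whence $\xi=0$ and $\partial\db\beta=0$. Such forms $\beta$ inject into $H_A^{1,0}$, since they are orthogonal to the image of $\partial$. Therefore $\dim K\leq n(\omega)+\dim H_A^{1,0}$.
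\end{proof}

For a K\"ahler metric, equality holds with $P=\omega\wedge H^{1,0}$.

\begin{corollary}\label{criterion}
Let $X$ be a threefold with $H^1(X;\scrO_X)=H^0(X;\Omega_X^2)=0$, or more generally with $H_A^{1,0}(X)=0$. Suppose that $X$ has a Hermitian metric with $n(\omega)\leq1$. Then $n(\omega)=1$, the $\partial\db$-lemma holds for $X$, and cup product polarizes the Hodge structure on $H^3(X)$. That is, $h$ is positive definite on $H^{3,0}$ and negative definite on $H^{2,1}$.
\end{corollary}
\begin{proof}
By Theorem~\ref{index}, $n(\omega)=1$ and $h$ is negative definite on $H^{2,1}_{BC}$. Lemma~\ref{reduction} gives the $\partial\db$-lemma, and then $H^{2,1}\cong H^{2,1}_{BC}$.
\end{proof}

\section{Bimeromorphic maps and smoothings}

In this section, the functions on which $q_\omega$ is evaluated are real, and $H^1(Y)$ denotes the Sobolev space.

\subsection{Functions with logarithmic poles}\label{poles}
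We recall a standard construction (compare \cite[\S2]{DP}). Let $\mathfrak a$ be a coherent ideal on a complex space, with compact zero set $Z$. Cover $Z$ by finitely many open sets on which $\mathfrak a$ is generated by tuples $a^{(k)}$. Choose cutoff functions $\theta_k\geq0$ supported in these sets, with $\sum\theta_k>0$ on $Z$, and put
$$u=\sum_k\theta_k|a^{(k)}|^2.$$
Near a point of $Z$ at which $\theta_k>0$, embed the space in $\Cee^M$ and write $a=a^{(k)}=(a_1,\dots,a_m)$. Expressing the other generators in terms of $a$ gives $u(x)=H_x(a(x),a(x))$, where $H_x$ is a positive definite Hermitian form depending smoothly on $x$. Hence, off $Z$, the form $dd^c\log u$ is the pullback under $x\mapsto(x,[a(x)])$ of a smooth closed $(1,1)$-form on an open set $B\times\Pee^{m-1}\subseteq\Cee^M\times\Pee^{m-1}$ which is positive along $\Pee^{m-1}$. In particular, near $Z$ it is bounded below by a negative multiple of any Hermitian metric.

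\subsection{Changing the metric near a subvariety}
Let $(Y,\omega)$ be a Hermitian threefold and $E\subset Y$ a proper analytic subset. Fix a smooth function $\rho\leq-2$ on $Y-E$ which tends to $-\infty$ along $E$ and satisfies $dd^c\rho\geq-C_0\omega$ for some $C_0>0$. Such a function exists by \S\ref{poles}. Put
$$\phi=-\log(-\rho),\qquad\Theta=dd^c\phi+C_0\omega.$$
Since $dd^c\phi=|\rho|^{-1}dd^c\rho+\ii\partial\phi\wedge\db\phi$, we have
\begin{equation}\label{DF}
\Theta\geq\ii\partial\phi\wedge\db\phi.
\end{equation}
Potentials with this property go back to Donnelly and Fefferman \cite{DoFe}. They give an inequality of Hardy type.

\begin{lemma}\label{hardy}
There is a constant $C$ such that $\int_{Y-E}f^2\,\Theta\wedge\omega^2\leq C\|f\|^2_{H^1}$ for all smooth $f$ on $Y$.
\end{lemma}
\begin{proof}
Replace $\rho$ by $\log(e^\rho+\delta)$ for a small $\delta>0$, and then by its regularized maximum with $1+\log\delta$. The new function is smooth on $Y$, is at most $-1$, and still satisfies $dd^c\rho\geq-C_0\omega$. So \eqref{DF} still holds. Let $I$ be the corresponding integral. Integrating by parts and using \eqref{DF},
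$$I\leq C\|f\|^2_{L^2}+C\int_Y(|df|+|f|)\,|f|\,|\partial\phi|\,dV\leq C\|f\|_{L^2}^2+C\|f\|_{H^1}I^{1/2},$$
with constants independent of $\delta$. Thus $I\leq C\|f\|^2_{H^1}$. Let $\delta\to0$ and apply Fatou's lemma.
\end{proof}

Let $\chi\colon\Ar\to[0,1]$ be smooth, equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. For $N\geq1$ put $s_N=\chi(\phi/N)$. This is a smooth function on $Y$, equal to $1$ near $E$, whose support $A_N$ shrinks to $E$ as $N\to\infty$. By \eqref{DF},
\begin{equation}\label{cutoff}
|ds_N|^2+|dd^cs_N|\leq\frac CN(1+\tr_\omega\Theta).
\end{equation}
Lemma~\ref{hardy} with $f=1$ then shows that $\|ds_N\|_{L^2}\to0$.

\begin{proposition}\label{change}
Let $\omega'$ be any other Hermitian metric on $Y$, and set $\omega_N=(1-s_N)\omega+s_N\omega'$. Then $n(\omega_N)\leq n(\omega)$ for all large $N$.
\end{proposition}
\begin{proof}
The metrics $\omega_N$ are uniformly equivalent to $\omega$. By \eqref{cutoff},
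$$\left|\omega_N\wedge dd^c\omega_N-\omega\wedge dd^c\omega\right|\leq C\left(\mathbf 1_{A_N}+N^{-1}\tr_\omega\Theta\right).$$
The volume of $A_N$ tends to zero. So the Sobolev embedding $H^1\subset L^3$ and Lemma~\ref{hardy} give numbers $\varepsilon_N\to0$ such that, for all $f$,
\begin{equation}\label{potential}
\left|\int_Yf^2\left(\omega_N\wedge dd^c\omega_N-\omega\wedge dd^c\omega\right)\right|\leq\varepsilon_N\|f\|^2_{H^1}.
\end{equation}

Let $\mathcal H\subseteq L^2(Y,\omega)$ be the orthogonal complement of the eigenfunctions of $\Delta-V_\omega$ with nonpositive eigenvalue. Suppose that $n(\omega_N)>n(\omega)$ along a sequence $N\to\infty$. Then there are smooth $f_N\in\mathcal H$ with $\|f_N\|_{L^2}=1$ and $q_{\omega_N}(f_N)\leq0$. By \eqref{potential} they are bounded in $H^1$. A subsequence converges, weakly in $H^1$ and strongly in $L^2$, to a nonzero $f\in\mathcal H$. On each compact subset of $Y-E$ we eventually have $\omega_N=\omega$. So lower semicontinuity of the Dirichlet integral and \eqref{potential} give $q_\omega(f)\leq0$, which contradicts the definition of $\mathcal H$.
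\end{proof}

\subsection{A comparison principle}
We say that a sequence of Hermitian threefolds $(X_k,\omega_k)$ \textsl{converges to $(Y-E,\omega)$} if there are open sets $U_k$ exhausting $Y-E$ and smooth open embeddings $\iota_k\colon U_k\to X_k$ such that the pulled back complex structures and metrics converge to those of $Y$, in $C^\infty$ on compact sets.

\begin{proposition}\label{comparison}
Suppose that $(X_k,\omega_k)$ converges to $(Y-E,\omega)$, where $\omega$ is a Hermitian metric on all of $Y$. Suppose also that there is a compact set $K\subseteq Y-E$ such that $d\omega_k=0$ outside $\iota_k(K)$ for all large $k$. Then $n(\omega_k)\leq n(\omega)$ for all large $k$.
\end{proposition}
\begin{proof}
Let $n=n(\omega)$. There are functions $e_1,\dots,e_n$ and a $c>0$ such that
\begin{equation}\label{coercive}
q_\omega(f)+\sum_j(f,e_j)_{L^2}^2\geq c\|f\|_{L^2}^2\qquad\text{for all }f\in H^1(Y);
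\end{equation}
take large multiples of the first $n$ eigenfunctions. After perturbing the $e_j$ in $L^2$ and decreasing $c$, we may assume that they have compact support in $Y-E$. Enlarge $K$ so that it contains these supports and has nonempty interior. Note that $V_\omega=0$ outside $K$.

Suppose that $n(\omega_k)>n$ for infinitely many $k$. For these $k$ there are nonzero smooth functions $f_k$ on $X_k$ with $q_{\omega_k}(f_k)\leq0$ and $(\iota_k^*f_k,e_j)=0$ for all $j$. Thus
$$\int_{X_k}|df_k|^2dV_k\leq\int_{\iota_k(K)}V_{\omega_k}f_k^2\,dV_k.$$
If $f_k$ vanished on $\iota_k(K)$, it would be constant and hence zero. So we may normalize it by $\int_K(\iota_k^*f_k)^2dV=1$. The Dirichlet integrals are then bounded. Since $Y-E$ is connected, a subsequence of the $\iota_k^*f_k$ converges on $Y-E$, weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$. The limit $f$ satisfies
\begin{equation}\label{limit}
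\int_{Y-E}|df|^2dV\leq\int_KV_\omega f^2dV,\qquad(f,e_j)=0,\qquad\int_Kf^2dV=1.
\end{equation}

Let $f^M=\max(-M,\min(f,M))$. Since $\|ds_N\|_{L^2}\to0$, the functions $(1-s_N)f^M$ converge to $f^M$ in the $H^1$ norm. Hence $f^M\in H^1(Y)$. Applying \eqref{coercive} to $f^M$ and letting $M\to\infty$ gives
$$\int_{Y-E}|df|^2dV-\int_KV_\omega f^2dV\geq c,$$
contrary to \eqref{limit}.
\end{proof}

\subsection{Blowups}
To apply Proposition~\ref{comparison}, we need K\"ahler metrics near the locus where the manifold changes. The following well-known fact supplies them. A K\"ahler form on a complex space is locally $dd^c$ of a function which is smooth and strictly plurisubharmonic in a local embedding.

\begin{lemma}\label{curve}
A compact analytic subset $Z$ of dimension at most one in a complex space has a neighborhood carrying a K\"ahler form.
\end{lemma}
\begin{proof}
Choose a smooth point $p_i$ of $Z$ on each one dimensional component. Then $Z-\{p_i\}$ is Stein, so by \cite{Siu} there is a strictly plurisubharmonic function $\psi$ on a neighborhood of it. Near $p_i$, take a strictly plurisubharmonic function $\psi_i$, and a holomorphic function $w$ which restricts to a coordinate on $Z$ centered at $p_i$. Scale $w$ so that these are defined near the disk $\{|w|\leq2\}\subseteq Z$.

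For $c$ large, $\psi+c\log|w|$ is greater than $\psi_i+1$ on the circle $|w|=2$ in $Z$, and less than $\psi_i-1$ on the circle $|w|=1/2$. Near the annulus between them, take $dd^c$ of the regularized maximum of these two functions. This patches $dd^c\psi$ to $dd^c\psi_i$.
\end{proof}

\begin{lemma}\label{blowup}
If $\mu\colon Y'\to Y$ is the blowup of a threefold along a point or a smooth curve $Z$, then $\nu(Y')\leq\nu(Y)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{curve} and Proposition~\ref{change}, there is a metric $\omega$ with $n(\omega)=\nu(Y)$ which is closed near $Z$. Let $D$ be the exceptional divisor. For a suitable curvature form $\alpha$ of $\scrO_{Y'}(-D)$, the forms $\mu^*\omega+k^{-1}\alpha$ are metrics for large $k$. They converge to $(Y-Z,\omega)$ and are closed on a fixed neighborhood of $D$. Now apply Proposition~\ref{comparison}.
\end{proof}

\begin{lemma}\label{ideal}
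Let $X_0$ be a normal compact complex space bimeromorphic to a threefold $Y$. Then some threefold $Y'$, obtained from $Y$ by successively blowing up points and smooth curves, is the blowup of $X_0$ along a coherent ideal whose zero set has dimension at most one.
\end{lemma}
\begin{proof}
By resolution of indeterminacy, we may assume that $Y\to X_0$ is a morphism. By Hironaka's Chow lemma \cite{Hironaka}, there is a nonzero coherent ideal $\mathfrak b$ such that $\Bl_{\mathfrak b}X_0\to X_0$ factors through $Y$. Replace $\mathfrak b$ by $\mathfrak b\cdot\mathfrak b^{-1}$, where $\mathfrak b^{-1}$ is the dual fractional ideal. The new blowup dominates the old one, since the factors of an invertible product of fractional ideals are invertible. As $X_0$ is normal, the zero set of $\mathfrak b$ now has dimension at most one.

Let $Y'\to Y$ be a sequence of blowups with smooth centers such that $\mathfrak b\scrO_{Y'}=\scrO(-A)$ is invertible. It factors through $\Bl_{\mathfrak b}X_0$. There is an effective divisor $F$, exceptional over $Y$, such that $-F$ is ample over $Y$, and hence over $\Bl_{\mathfrak b}X_0$. So $-F-mA$ is ample over $X_0$ for large $m$. Then $Y'$ is the blowup of the direct image of $\scrO(-k(F+mA))$ for a suitable $k$. The zero set of this ideal is the image of $F+mA$, which has dimension at most one.
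\end{proof}

\subsection{Smoothings}
Let $\pi\colon\mathcal X\to S$ be a proper flat morphism of complex spaces, with fibers $X_t$. Fix $0\in S$, and assume that $X_0$ is normal, connected and of dimension three. The nearby fibers are then connected. A statement about \textsl{all small smoothings} of $X_0$ means that, for each such $\pi$, it holds for all smooth fibers $X_t$ with $t\neq0$ in some neighborhood of $0$.

\begin{theorem}\label{smoothing}
Let $Y$ be a threefold bimeromorphic to $X_0$. Then
$$\nu(X_t)\leq\nu(Y)$$
for all small smoothings $X_t$ of $X_0$. In particular, $\nu$ is a bimeromorphic invariant of threefolds.
\end{theorem}
\begin{proof}
By Lemmas~\ref{blowup} and \ref{ideal}, we may assume that $\mu\colon Y\to X_0$ is the blowup of an ideal whose zero set $Z$ has dimension at most one. Put $E=\mu^{-1}(Z)$, so that $Y-E=X_0-Z$. Let $\mathfrak a\subseteq\scrO_{\mathcal X}$ be the preimage of this ideal. Its zero set is again $Z$.

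Let $u$ be the function associated to $\mathfrak a$ in \S\ref{poles}, and let $\gamma$ be a K\"ahler form near $Z$ in $\mathcal X$, given by Lemma~\ref{curve}. Set
$$\eta=\gamma+\varepsilon\,dd^c\log u.$$
Take $\varepsilon>0$ small, and let $\mathcal W$ be a small neighborhood of $Z$ in $\mathcal X$. By \S\ref{poles} and the compactness of $Z$, the form $\eta$ on $\mathcal W-Z$ is locally the pullback of a K\"ahler form on $B\times\Pee^{m-1}$ under the embedding $x\mapsto(x,[a(x)])$. This has two consequences. First, $\eta$ restricts to a K\"ahler form on $X_t\cap\mathcal W$ for each smooth fiber with $t\neq0$, since such a fiber misses $Z$. Second, the restriction of $\eta$ to $X_0$ extends to a K\"ahler form on a neighborhood of $E$ in $Y$, because $Y$ is locally the closure of the image of $X_0-Z$.

By Proposition~\ref{change}, there is a metric $\omega$ on $Y$ which equals $\eta$ near $E$ and has $n(\omega)=\nu(Y)$. Near each point of $X_0-Z$ the family is a product. Using a partition of unity, extend $\omega$ to a smooth relative real $(1,1)$-form $\tilde\omega$ on a neighborhood of $X_0-Z$. Let $\theta$ be a cutoff function supported in $\mathcal W$ and equal to $1$ near $Z$, with support so small that $\omega=\eta$ on its intersection with $X_0-Z$. Define
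\begin{equation}\label{transplant}
\omega_t=\big(\theta\eta+(1-\theta)\tilde\omega\big)\big|X_t.
\end{equation}
By properness, this is a Hermitian metric on every smooth fiber with $t\neq0$ near $0$. It is closed on the intersection of $X_t$ with a fixed neighborhood of $Z$.

Along any sequence of such points $t_k\to0$, differentiable trivializations of the family over compact subsets of $X_0-Z$ show that $(X_{t_k},\omega_{t_k})$ converges to $(Y-E,\omega)$. Proposition~\ref{comparison} gives $n(\omega_{t_k})\leq\nu(Y)$ for large $k$. This proves the first statement. For the second, apply the first to the constant family $X\times\Cee\to\Cee$, where $X$ is a threefold bimeromorphic to $Y$, and then exchange $X$ and $Y$.
\end{proof}

\begin{corollary}\label{hodge}
Suppose that $X_0$ is bimeromorphic to a threefold $Y$ with $\nu(Y)\leq1$, for example to a K\"ahler threefold.
\begin{itemize}
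\item[\rm(i)] All small smoothings with $H^1(X_t;\scrO_{X_t})=H^0(X_t;\Omega^2_{X_t})=0$ satisfy the $\partial\db$-lemma, and cup product polarizes their $H^3$.
\item[\rm(ii)] If $X_0$ has rational singularities and $H^1(Y;\scrO_Y)=H^0(Y;\Omega^2_Y)=0$, then all small smoothings satisfy the hypothesis of {\rm(i)}.
\end{itemize}
\end{corollary}
\begin{proof}
Part (i) follows from Theorem~\ref{smoothing} and Corollary~\ref{criterion}. For (ii), we may assume that $Y$ is a resolution of $X_0$. Then $H^1(X_0;\scrO_{X_0})=0$, so $H^1(X_t;\scrO_{X_t})=0$ by semicontinuity.

Suppose that smooth fibers with $H^0(\Omega^2)\neq0$ accumulate at $0$. Replace $S$ by a minimal reduced analytic germ in which they accumulate; this germ is irreducible. Outside a proper analytic subset, the fibers are smooth and $h^0(\Omega^2)$ is constant, and by minimality this constant is positive. After pulling back to a disk, we may therefore assume that $S$ is a disk and that $X_t$ is smooth with $H^0(\Omega^2_{X_t})\neq0$ for all $t\neq0$.

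The coherent sheaf $\pi_*\Omega^2_{\mathcal X/S}$ then has positive rank. Take a section near $0$ which is not torsion, and restrict it to the locus where $\pi$ is smooth. Dividing by a suitable power of $t$, we obtain a nonzero holomorphic $2$-form on the regular locus of $X_0$. On a space with rational singularities, every holomorphic form on the regular locus extends to a resolution \cite{KS}. This contradicts $H^0(Y;\Omega_Y^2)=0$.
\end{proof}

In (ii), the smoothing $X_t$ again satisfies all the hypotheses imposed on $Y$, so the construction can be iterated.

\section{Balanced metrics on Clemens manifolds}

\subsection{Notation}
Let $X$ be a K\"ahler threefold with $H^1(X;\scrO_X)=H^2(X;\scrO_X)=0$. Let $C_i$ be finitely many disjoint smooth rational curves in $X$ with normal bundle $\scrO(-1)\oplus\scrO(-1)$, and let $X_0$ be the space obtained by contracting them to ordinary double points. Let $Y$ be the blowup of $X$ along the $C_i$, with exceptional divisor $E=\bigcup E_i$. Then $Y$ is K\"ahler, and it is also the blowup of $X_0$ at its double points.

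Given a deformation $\pi\colon\mathcal X\to S$ of $X_0$, choose coordinates $z\in\Cee^4$ near each double point in which $X_t$ has the equation $\sum z_j^2=\tau(t)$. If $X_t$ is smooth then $\tau(t)\neq0$. Hence
$$\eta=dd^c\left(|z|^2+\log|z|^2\right)$$
is a K\"ahler form on this part of $X_t$, and also on a neighborhood of $E_i$ in $Y$. For small $r>0$, let $X_t(r)$ be the complement in $X_t$ of the sets $\{|z|<r\}$.

\subsection{The metric on the resolution}

\begin{lemma}\label{model}
There is a balanced metric $\omega$ on $Y$ with $n(\omega)\leq1$ which is a constant multiple of $\eta$ near each $E_i$.
\end{lemma}
\begin{proof}
The group $SO(4)$ acts on a neighborhood $N_i=\{|z|<r_0\}$ of $E_i$ in $Y$. We first find a K\"ahler form on $Y$ which is invariant near each $E_i$.

Let $\omega_0$ be any K\"ahler form. Its average over $SO(4)$ is cohomologous to $\omega_0$ on $N_i$. Since $H^1(N_i;\scrO)=0$, this average is $\omega_0+dd^c\varphi$ for a smooth function $\varphi$, which is bounded after shrinking $N_i$. Let $\theta$ be a cutoff function supported in $N_i$ and equal to $1$ near $E_i$. For small $\delta>0$, the function $\varphi_0=\delta\theta\log|z|^2$ satisfies $\omega_0+dd^c\varphi_0>0$ off $E_i$. For $A$ large, the regularized maximum of $\varphi_0$ and $\varphi-A$ equals $0$ near the boundary of $N_i$ and $\varphi-A$ near $E_i$. Adding its $dd^c$ to $\omega_0$, for each $i$, gives the required K\"ahler form.

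Apply Proposition~\ref{change} to this form, with $\rho=\log|z|^2+\text{const}$ and $\omega'=\eta$ near $E$. For large $N$ we obtain a metric $\omega_N$ with $n(\omega_N)\leq1$ which equals $\eta$ near $E$. It is closed outside shells $\{r_1\leq|z|\leq r_2\}$, and it is invariant near these shells. There is a unique real $1$-form $\vartheta$ with $d(\omega_N^2)=\vartheta\wedge\omega_N^2$. It is supported in the shells and is invariant.

Now $SO(4)$ is transitive on each level set of $\rho$. The stabilizer of a point is a circle which fixes no nonzero vector in the complex tangent space of the level set. Hence $\vartheta=a(\rho)\,d\rho+b(\rho)\,Jd\rho$. On a level set, $d(\omega_N^2)$ restricts to $b(\rho)$ times the volume form $Jd\rho\wedge\omega_N^2$, so Stokes' theorem gives $b=0$. Thus $\vartheta=d\psi$ for a smooth function $\psi$ on $Y$ which is constant near each $E_i$. The metric $\omega=e^{-\psi/2}\omega_N$ is balanced, and $n(\omega)=n(\omega_N)$ by Lemma~\ref{conformal}.
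\end{proof}

\subsection{An estimate away from the double points}
The next lemma will let us restore the balanced condition on $X_t$ without changing the metric near the vanishing cycles. Norms are taken with respect to a fixed Hermitian metric on $\mathcal X$.

\begin{lemma}\label{hartogs}
For each small $r>0$ there is a constant $C$ such that, for all $t$ near $0$ and all smooth $(2,0)$-forms $\sigma$ on $X_t$,
$$\sup_{X_t(r)}|\sigma|\leq C\sup_{X_t(r)}|\db\sigma|.$$
\end{lemma}
\begin{proof}
On the shell $r\leq|z|\leq4r$, write $\sigma\wedge dz_j=\sigma_j\varpi$, where $\varpi$ is the residue volume form of the quadric. Uniformly in $t$, the norm $|\sigma|$ is comparable to $\max_j|\sigma_j|$, and $|\db\sigma_j|\leq C|\db\sigma|$.

Let $x\in X_t$ with $r\leq|x|\leq3r$. The equations $\sum x_jv_j=\sum\bar x_jv_j=0$ define a subspace of $\Cee^4$ of dimension at least two, so they have a unit solution $v$ with $\sum v_j^2=0$. The line $x+\lambda v$ lies on the quadric, and along it $|z|^2=|x|^2+|\lambda|^2$. So the part of this line with $|z|\leq4r$ is a disk in the shell, centered at $x$, with boundary in $|z|=4r$. Applying the Cauchy-Pompeiu formula to the $\sigma_j$ on these disks gives
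\begin{equation}\label{disks}
\sup_{X_t(r)}|\sigma|\leq C\Big(\sup_{X_t(3r)}|\sigma|+\sup_{X_t(r)}|\db\sigma|\Big).
\end{equation}

If the lemma fails, there are $t_k\to0$ and forms $\sigma^{(k)}$ on $X_{t_k}$ with $\sup|\sigma^{(k)}|=1$ and $\sup|\db\sigma^{(k)}|\to0$ on $X_{t_k}(r)$. By interior estimates for $\db$, a subsequence converges locally uniformly to a holomorphic $2$-form $\sigma$ on the interior of $X_0(r)$. By \eqref{disks}, $\sigma\neq0$. Hartogs' theorem on the normal Stein space $\{\sum z_j^2=0,\ |z|<4r\}$ extends the functions $\sigma_j$ to that space. So $\sigma$ extends to the regular locus $X-\bigcup C_i$ of $X_0$, and then across the curves to $X$. But $h^{2,0}(X)=h^{0,2}(X)=0$, a contradiction.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{main}
Let $X$ be a K\"ahler threefold with $H^1(X;\scrO_X)=H^2(X;\scrO_X)=0$, and let $X_0$ be obtained from $X$ by contracting disjoint smooth rational curves of type $(-1,-1)$. Then every small smoothing $X_t$ of $X_0$ has a balanced metric $\omega$ for which
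$$\Delta-|\partial\omega|^2$$
has exactly one nonpositive eigenvalue. The existence of this metric implies the $\partial\db$-lemma for $X_t$ and the Hodge-Riemann inequalities on $H^3(X_t)$. In particular, this holds for Clemens manifolds.
\end{theorem}
\begin{proof}
It suffices to treat a sequence of smooth fibers $X_k=X_{t_k}$, with $t_k\to0$, for large $k$. Let $\omega_Y$ be the metric of Lemma~\ref{model}. Define metrics $\omega_k$ on $X_k$ from $\omega_Y$ by \eqref{transplant}, using the appropriate multiple of $\eta$ at each double point. They converge to $(Y-E,\omega_Y)$, and for some fixed small $r$ they are closed on the sets $\{|z|<4r\}$.

Since $\omega_Y$ is balanced, the forms $\iota_k^*d(\omega_k^2)$ tend to zero in $C^\infty$. They are closed $5$-forms supported in $X_0(3r)$. Let $U$ be the interior of $X_0(2r)$. Then $H^5_c(U;\Ar)$ is dual to $H^1(U;\Ar)\cong H^1(X-\bigcup C_i;\Ar)=0$. Hence
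$$d(\omega_k^2)=d\Gamma_k,$$
where the $\Gamma_k$ are real $4$-forms supported in $\iota_k(\overline U)$. By the open mapping theorem, they can be chosen to tend to zero in $C^\infty$.

Next we remove the $(1,3)$ and $(3,1)$ components of $\Gamma_k$. By Lemma~\ref{hartogs}, there are $\varepsilon_k\to0$ such that
$$\left|\int_{X_k}\sigma\wedge\Gamma_k^{1,3}\right|\leq\varepsilon_k\sup_{X_k(r)}|\db\sigma|$$
for all smooth $(2,0)$-forms $\sigma$. The Hahn-Banach theorem gives a $(1,2)$-current $T_k$ of order zero, supported in $X_k(r)$ and of mass at most $\varepsilon_k$, with $\db T_k=\Gamma_k^{1,3}$.

Over a neighborhood of $X_k(r)$, take a parametrix for the Dolbeault complex,
$$\operatorname{Id}=\db Q_k+Q_k\db+R_k,$$
where $Q_k$ is pseudodifferential of order $-1$, $R_k$ is smoothing, and both kernels are supported close to the diagonal. Since the complex structures converge there in $C^\infty$, these operators can be chosen with bounds independent of $k$. Then
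$$\zeta_k=T_k-\db Q_kT_k=Q_k\Gamma_k^{1,3}+R_kT_k$$
is a smooth $(1,2)$-form supported in $X_k(r/2)$. It tends to zero in $C^\infty$, and $\db\zeta_k=\Gamma_k^{1,3}$.

It follows that
$$\Phi_k=\omega_k^2-\Gamma_k+d(\zeta_k+\bar\zeta_k)$$
is a closed real $(2,2)$-form. It equals $\omega_k^2$ on the sets $\{|z|<r/2\}$, and $\Phi_k-\omega_k^2\to0$ in $C^\infty$. So for large $k$ it is positive, and hence is the square of a unique Hermitian metric $\omega_k'$ \cite{Michelsohn}. The metrics $\omega_k'$ are balanced, converge to $(Y-E,\omega_Y)$, and are closed on the sets $\{|z|<r/2\}$. By Proposition~\ref{comparison}, $n(\omega_k')\leq1$ for large $k$.

Finally, ordinary double points are rational singularities, so Corollary~\ref{hodge}(ii) gives $H^1(X_k;\scrO)=H^0(X_k;\Omega^2)=0$. The theorem now follows from Corollary~\ref{criterion} and Remark~\ref{balancedremark}.
\end{proof}

\section{Concluding remarks}

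\begin{remark}
The cohomological hypothesis in Corollary~\ref{criterion} cannot be dropped. The standard Calabi-Eckmann structure on $S^3\times S^3$ has a pluriclosed metric, for which $n(\omega)=1$, but it does not satisfy the $\partial\db$-lemma.
\end{remark}

\begin{remark}
The invariant $\nu$ is unbounded. On any threefold there is an exact sequence
$$0\to H^{1,0}_\partial\to H_A^{1,0}\xrightarrow{\ \partial\ }H^{2,0}_{BC}\to H_\partial^{2,0}\xrightarrow{\ \db\ }H^{2,1}_{BC},$$
and $h$ vanishes on the image of the last map. Taking this image for $P$ in Theorem~\ref{index} gives
$$\nu(X)\geq1-h^{0,1}+h^{0,2}-h^{2,0}.$$
For the twistor space of a simply connected anti-self-dual four-manifold, the right side is $1+b^+$ \cite{Hitchin}. By Taubes \cite{Taubes}, $b^+$ can be arbitrarily large.
\end{remark}

\begin{remark}
Two questions remain open. The first is the converse of Corollary~\ref{criterion}: does a threefold with $b_1=0$ which satisfies the $\partial\db$-lemma and has polarized $H^3$ always have $\nu=1$? The second arises because the condition $n(\omega)\leq1$ is open, so that the metrics of Theorem~\ref{main} are far from unique. It would be of interest to know whether a natural differential equation singles out one of them.
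\end{remark}

\end{document}
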